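\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\bo}{\mathfrak b}
\newcommand{\n}{\mathfrak n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\oG}{\overline G}
\newcommand{\og}{\overline g}
\newcommand{\hu}{\widehat u}
\newcommand{\jj}{\mathsf j}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Yangian transfer matrices and quantum singularity theory]{Quantum Drinfeld-Sokolov monodromy, Yangians and quantum singularity theory}
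\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we construct the quantum monodromy matrix of the Drinfeld-Sokolov hierarchy of any simple Lie algebra $\g$, quantized with respect to its first Poisson bracket. We prove that it satisfies the fusion and $RTT$ relations of the Yangian $Y(\g)$. Its traces are commuting operators on the Fock space, entire in the spectral parameter and in $\hbar$, and they represent the Grothendieck ring of $Y(\g)$. In type $ADE$ we prove that they commute with the quantum double ramification hierarchy of the corresponding simple singularity and that their expansion at infinity generates exactly its Hamiltonians. The quantization coming from the moduli space of curves is thus an instance of the quantum inverse scattering method, and its quantum group is the Yangian.
\end{abstract}

\maketitle
\tableofcontents

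\section*{Introduction}

In \cite{DS84} Drinfeld and Sokolov attached to each simple Lie algebra $\g$ a bi-Hamiltonian hierarchy whose integrability is carried by one object, the monodromy of a Lax operator. Its traces are entire in the spectral parameter and in involution, and the local Hamiltonians appear in their expansion at infinity. In type $ADE$ this hierarchy governs the Dubrovin-Saito, or Fan-Jarvis-Ruan-Witten, cohomological field theory (CohFT) of a simple singularity \cite{GM05,FGM10,FJR13,LRZ15}.\\

The double ramification (DR) hierarchy \cite{Bur15} gives a second description of the same system \cite{BLS24}, and it comes with a quantization of the first Poisson bracket \cite{BR16}. The quantum Hamiltonians were computed for $A_1$, $A_2$, $A_3$ in \cite{BR16,BDGR20}, and for $D_4$ by du Crest de Villeneuve and Rossi \cite{CR19}, whose paper is our starting point. They commute because of relations in the cohomology of the moduli space of curves. The construction provides no quantum monodromy, no $R$-matrix and no quantum group. To our knowledge these were missing even for the KdV hierarchy.\\

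Much more is known for the second Poisson bracket, whose quantization is a $W$-algebra. Its local integrals of motion were found by Feigin and Frenkel \cite{FF96}, and Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ96} introduced transfer matrices based on a quantum affine algebra; see also \cite{FF11}. For the first bracket, which contains the derivative of the delta function, exchange relations were discussed by Tsyplyaev \cite{Tsy81} and the first quantum KdV charges were studied in \cite{FW92,Pog01}. More recent work \cite{Dub16,RY21,IR24,Wan24} concerns the local Hamiltonians.\\

In this paper we construct the missing structure. For every simple $\g$ and every finite dimensional module $W$ over the Yangian $Y(\g)$ we define a quantum monodromy matrix $M_W(\lambda)$. It is the Weyl quantization of the holonomy of
$$\p_x+f+q(x)+\lambda e_\theta+\hbar J(e_\theta),$$
that is, of the Drinfeld-Sokolov operator corrected by one Yangian generator. One logarithmic shift of $\lambda$ removes all divergences. These matrices satisfy the $RTT$ relations, and their traces $T_W(\lambda)$ satisfy
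$$T_V(\lambda)\,T_W(\lambda)=T_{V\otimes W}(\lambda),\qquad [T_V(\lambda),T_W(\lambda')]=0$$
(Theorem \ref{thm:RTT}). The traces act on the Fock space of the reduced fields. On each of its levels they are entire functions of $\lambda$, of $\hbar$ and of the zero modes (Theorem \ref{thm:entire}).\\

Our main result is that, for every simple singularity, these are the transfer matrices of the quantum DR hierarchy (Theorem \ref{thm:main}). They commute with all its Hamiltonians, and the coefficients of the expansions of $\log T_W(\lambda)$ at infinity span exactly the space of these Hamiltonians. We establish the expansion at each order in $\hbar$ and in the fields. We do not construct Baxter operators or diagonalize the transfer matrices.\\

Several ideas are borrowed. The fusion of two holonomies follows Sklyanin's treatment of the nonlinear Schr\"odinger equation \cite{Skl82}. In the theory of line defects it is known that fusion produces the Yangian coproduct \cite{CWY18} and that renormalization moves the spectral parameter \cite{BG04,GLW21}. We prove locality of the logarithm by the replica method, used for Wilson lines in \cite{GLSW10}. Finally, as in \cite{CR19}, homogeneity bounds the quantum corrections to a DR Hamiltonian.

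\section{Drinfeld-Sokolov and double ramification hierarchies}

In this section we fix notation and state the known results that we use. The variable $x$ runs over $S^1=\mathbb R/2\pi\mathbb Z$ and repeated indices are summed.

\subsection{Lax operator and first Poisson structure}

Let $\g$ be a complex simple Lie algebra of rank $N$, with Coxeter number $h$, dual Coxeter number $h^\vee$ and positive Borel subalgebra $\bo=\mathfrak h\oplus\n$. Let $f$ be a sum of negative simple root vectors and $e_\theta$ a highest root vector. Fix a basis $X_a$ of $\bo$ made of root vectors and elements of $\mathfrak h$, and let $p_a$ be the height of $X_a$. The Lax operator and its infinitesimal gauge transformations are
$$\mathscr L=\p_x+f+\lambda e_\theta+q(x),\quad q=q^aX_a,\qquad \delta_\nu q=[\nu,f+q]-\p_x\nu,\quad \nu(x)\in\n .$$
Let $\Omega$ be the Casimir tensor of the invariant form with $(\theta,\theta)=2$, and put $r=[e_\theta\otimes1,\Omega]$. This tensor is skew-symmetric and $\n$-invariant. It has $\mathfrak h$-weight $\theta$, so it lies in $\bo\otimes\bo$. Writing $r=r^{ab}X_a\otimes X_b$ we have
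\begin{equation}\label{eq:r}
r^{ab}\neq0\ \Rightarrow\ p_a+p_b=h-1,\qquad r^{ab}X_aX_b=\tfrac12r^{ab}[X_a,X_b]=h^\vee e_\theta .
\end{equation}
The last equality holds because the Casimir acts by $2h^\vee$ on $\g$. We consider the constant Poisson bracket $\{q^a(x),q^b(y)\}=r^{ab}\delta(x-y)$. We give $\p_x^kq^a$ the \emph{weight} $p_a+1+k$, and we give $\hbar$ the weight $h$.

Let $\mathfrak s$ be a graded complement of $[f,\n]$ in $\bo$. By \cite{DS84}, each $q$ is obtained from a unique $\mathfrak s$-valued function by a unique gauge transformation $\exp(\mathrm{ad}\,\nu)$, and both are given by homogeneous differential polynomials in $q$. Hence the gauge invariant differential polynomials are freely generated by $N$ elements. Their weights $h=d_1\geq\dots\geq d_N=2$ are the degrees of the Weyl group. The bracket above restricts on them to the first Drinfeld-Sokolov structure. Its leading term is the Saito metric \cite{DLZ08}. The other terms are removed by the Darboux theorem of \cite{Get02}, which rests on the Poincar\'e lemma and so preserves polynomiality and weights. We thus have generators $u^\alpha$, homogeneous of weight $d_\alpha$, such that
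\begin{equation}\label{eq:darboux}
\{u^\alpha(x),u^\beta(y)\}=2\pi\,\eta^{\alpha\beta}\delta'(x-y).
\end{equation}
Here $\eta$ is constant and nondegenerate, and $\eta^{\alpha\beta}=0$ unless $d_\alpha+d_\beta=h+2$.

The element $\Lambda=f+e_\theta$ is regular semisimple. Let $\mathfrak h'$ be its centralizer. For $\lambda=z^h$, the inner automorphism multiplying height $p$ by $z^{-p}$ turns $\mathscr L$ into $\p_x+z\Lambda+\sum z^{-p_a}q^aX_a$. This operator is formally conjugate to
\begin{equation}\label{eq:abel}
\p_x+z\Lambda+\sum_{s\geq1}z^{-s}H_s,
\end{equation}
where $H_s$ is an $\mathfrak h'$-valued differential polynomial of weight $s+1$. The Drinfeld-Sokolov Hamiltonians are the gauge invariant functionals $\int\mu(H_s)dx$, $\mu\in(\mathfrak h')^*$. We denote their span by $\cH$.

\subsection{Star products and Fock space}

Write $q^a=\sum q^a_ke^{ikx}$ and $u^\alpha=\sum u^\alpha_ke^{ikx}$. The \emph{index} of a monomial in the modes is the sum of its mode numbers $k$. Let $\cA_q$ and $\cA_u$ be the spaces of formal power series in $\hbar$ and the respective modes in which the index takes finitely many values. They carry the star products
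\begin{align}
F\star G&=F\exp\Big(\frac{\hbar}{2\pi}r^{ab}\Big(\tfrac12\overleftarrow{\p}_{q^a_0}\overrightarrow{\p}_{q^b_0}+\sum_{k>0}\overleftarrow{\p}_{q^a_k}\overrightarrow{\p}_{q^b_{-k}}\Big)\Big)G,\label{eq:starq}\\
F\star G&=F\exp\Big(\sum_{k>0}i\hbar k\,\eta^{\alpha\beta}\overleftarrow{\p}_{u^\alpha_k}\overrightarrow{\p}_{u^\beta_{-k}}\Big)G,\label{eq:staru}
\end{align}
which quantize the two brackets. The second is the one of \cite{BR16}. For factors of given indices, each coefficient of a product depends on finitely many coefficients of the factors. We call an operation with this property \emph{continuous}. A \emph{local functional} is the integral of a differential polynomial with coefficients in $\C[\hbar]$. It has index zero.

The Fock space is $\C[u^\alpha_k:k<0]=\bigoplus_{n\geq0}\mathsf F_n$, where the level $\mathsf F_n$ is the part of index $-n$. For $k>0$ the mode $u^\alpha_k$ acts as $i\hbar k\,\eta^{\alpha\beta}\p/\p u^\beta_{-k}$, and the zero modes are parameters. An element of $\cA_u$ of index zero acts on each $\mathsf F_n$ by a finite matrix with entries in $\C[[u_0^1,\dots,u_0^N,\hbar]]$.

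\subsection{Quantum double ramification hierarchy of a simple singularity}

Let $\g$ be of type $ADE$ and let $c_{g,n}$ be the Dubrovin-Saito CohFT of the corresponding singularity, with homogeneous basis $e_1,\dots,e_N$ and unit $e_1$. Let $\mathbb E$ be the Hodge bundle. Up to constants, the quantum DR Hamiltonians are $\oG_{\alpha,-1}=\eta_{\alpha\beta}u^\beta_0$ and, for $d\geq0$,
$$\oG_{\alpha,d}=\sum_{g,n,l}\frac{(-\eps^2)^l(i\hbar)^{g-l}}{n!}\sum_{k_1+\dots+k_n=0}\Big(\int_{\mathrm{DR}_g(0,k_1,\dots,k_n)}\hspace{-1cm}c_l(\mathbb E)\,\psi_1^d\,c_{g,n+1}(e_\alpha,e_{\alpha_1},\dots,e_{\alpha_n})\Big)u^{\alpha_1}_{k_1}\cdots u^{\alpha_n}_{k_n}.$$
They commute for \eqref{eq:staru}, and they are integrals of densities in which the coefficient of $\eps^a\hbar^b$ has at most $a+2b$ derivatives \cite{BR16}. They are homogeneous of degree $h(d+2)+2-d_\alpha$ under
\begin{equation}\label{eq:scaling}
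(u^\beta,\eps,\hbar)\mapsto(t^{d_\beta}u^\beta,t\eps,t^{h+2}\hbar).
\end{equation}
So all nonzero values of $\eps$ are equivalent. Once $\eps$ is fixed, $\oG_{\alpha,d}$ is a local functional of weight at most $h(d+2)+2-d_\alpha$, and $\og_{\alpha,d}=\oG_{\alpha,d}|_{\hbar=0}$ is homogeneous of that weight.

\begin{theorem}[\cite{GM05,DLZ08,FGM10,LRZ15,BLS24}]\label{thm:classical}
In type $ADE$, for a suitable $\eps\neq0$, the generators in \eqref{eq:darboux} can be chosen so that $\eta$ is the metric of the CohFT and the $\og_{\alpha,d}$ span $\cH$.
\end{theorem}

This combines the identification of the Drinfeld-Sokolov and Dubrovin-Zhang hierarchies with the DR/DZ equivalence; see also \cite{BR24} for the matching of brackets and Hamiltonians, and \cite{CR19} for a direct verification in type $D_4$. The Miura transformations involved are homogeneous, hence polynomial, and the constant in \eqref{eq:darboux} is adjusted by \eqref{eq:scaling}. In type $ADE$ we always make this choice of $\eps$ and $u^\alpha$.

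\section{Quantum monodromy matrix}

In this section and the next $\g$ is any simple Lie algebra. We first quantize the monodromy in the variables $q^a$, whose bracket contains no derivatives.

\subsection{Weyl ordering and normal ordering}

Let $\cB$ be the space of formal power series in $\hbar$ and $q$ whose terms have the form $\hbar^l\int K_{a_1\dots a_n}(x_1,\dots,x_n)\prod q^{a_i}(x_i)dx_i$ with symmetric $L^2$ kernels. Convergence in $\cB$ means $L^2$ convergence of each kernel. Let $P^{ab}(x,y)$ be $\hbar$ times the kernel of a bounded operator on $L^2$. Then
$$F\star_PG=\sum_{n\geq0}\frac1{n!}\Big\langle\frac{\delta^nF}{\delta q^n},P^{\otimes n}\frac{\delta^nG}{\delta q^n}\Big\rangle$$
is a product on $\cB$. Each of its kernels is built by composing two Hilbert-Schmidt operators with a bounded one. Hence $F\star_PG$ converges if $F$ and $G$ converge in $\cB$ and $P$ converges strongly with bounded norm.

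For $0<\tau<1$ put $\varphi_\tau(y)=\log\max(\tau,|\sin\frac y2|)$ and
$$C^{ab}_\tau(x,y)=\frac{\hbar}{2\pi i}r^{ab}\varphi_\tau'(y-x),\qquad \Delta_\tau=\frac12\iint C^{ab}_\tau(x,y)\frac{\delta^2}{\delta q^a(x)\delta q^b(y)}dx\,dy .$$
The kernel $C_\tau$ is bounded and symmetric. Let $*$ be the Moyal product, given by $P=\frac\hbar2r\,\delta(x-y)$, and let $\star_\tau$ be the product given by $P_\tau=\frac\hbar2r\,\delta(x-y)+C_\tau$. The Leibniz rule gives
\begin{equation}\label{eq:wick}
e^{\Delta_\tau}(F*G)=(e^{\Delta_\tau}F)\star_\tau(e^{\Delta_\tau}G).
\end{equation}
Convolution with $\varphi'_\tau$ is a truncated Hilbert transform, so it converges strongly with bounded norm as $\tau\to0$. Since $\frac12+\sum_{k>0}e^{ikx}=\pi\delta(x)+\frac i2\,\mathrm{p.v.}\cot\frac x2$, the limit of $\star_\tau$ is the product $\star$ of \eqref{eq:starq}.

\subsection{Renormalization}\label{sec:ren}

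Let $W$ be a finite dimensional $\g$-module and let $\jj=\jj_0+\hbar\jj_1$ with $\jj_0,\jj_1\in\End W$. Put $A(x)=f+\jj+q(x)$ and
$$\Hol(W,\jj)=\sum_{m\geq0}\int_{0<x_1<\dots<x_m<2\pi}A(x_1)\cdots A(x_m)\,dx .$$
This is an element of $\End W\otimes\cB$. We define
\begin{equation}\label{eq:M}
M(W,\jj)=\lim_{\tau\to0}M_\tau(W,\jj),\qquad M_\tau(W,\jj)=e^{\Delta_\tau}\Hol\Big(W,\ \jj+\frac{\hbar h^\vee\log\tau}{2\pi i}\,e_\theta\Big).
\end{equation}
All our estimates come from the following lemma. Given $0=x_0<x_1<\dots<x_n<x_{n+1}=2\pi$, we call $y_i=x_{i+1}-x_i$ the \emph{gaps}. The letter $C$ denotes constants that may change from line to line.

\begin{lemma}\label{lem:estimate}
Choose $k$ disjoint pairs $\{i,j\}$ of non-consecutive elements of $\{1,\dots,n\}$, and a subset $S\subset\{1,\dots,n\}$ with $l$ elements. Then, with an absolute constant $C$,
$$\int_{0<x_1<\dots<x_n<2\pi}\ \prod_{\{i,j\}}\Big|\cot\frac{x_j-x_i}2\Big|\ \prod_{i\in S}(y_{i-1}y_i)^{-1/8}\,dx\ \leq\ \frac{C^n\,n^{k+l/4}}{n!}.$$
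\end{lemma}

\begin{proof}
Each pair cuts the circle into two arcs. Both contain at least two gaps, the outer one because it contains $x_0$. The cotangent is at most $C$ times the sum of the inverse lengths of the two arcs. At the cost of a factor $C^k$ we may therefore choose one arc for each pair and replace the cotangent by its inverse length.

Any $j$ of the chosen arcs contain together at least $3j/2$ gaps. Indeed their endpoints are distinct, so a connected component of their union made of $j'$ arcs contains at least $\max(2,2j'-1)\geq3j'/2$ gaps. Apply Hall's marriage theorem to three copies of each arc and two copies of each gap. It assigns to each arc three of its gaps, possibly with repetition, in such a way that each gap is used at most twice in all. The inverse length of an arc is at most the product of $y^{-1/3}$ over its three gaps.

The integrand is now at most $\prod y_i^{-\vartheta_i}$, with $0\le\vartheta_i\leq\frac23+\frac14<1$ and $\vartheta:=\sum\vartheta_i=k+l/4$. This has the Dirichlet integral $(2\pi)^{n-\vartheta}\prod\Gamma(1-\vartheta_i)/\Gamma(n+1-\vartheta)$, and $n!/\Gamma(n+1-\vartheta)\leq(n+1)^\vartheta$.
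\end{proof}

\begin{proposition}\label{prop:limit}
The limit \eqref{eq:M} exists in $\End W\otimes\cB$, locally uniformly in $\jj_0$ and $\jj_1$.
\end{proposition}

\begin{proof}
We expand $M_\tau$ in diagrams. A \emph{diagram} consists of points $0<x_1<\dots<x_m<2\pi$, over which we integrate. Each point is of one of three kinds:
\begin{itemize}
\item a leg, carrying $q^a(x_i)X_a$;
\item a vertex, carrying $\hbar\jj_1$;
\item an end of a chord. A chord from $x_i$ to $x_j>x_i$ carries $\frac\hbar{2\pi i}r^{ab}\varphi'_\tau(x_j-x_i)$, with $X_a$ placed at $x_i$ and $X_b$ at $x_j$.
\end{itemize}
The gap $y_i$ carries $U(y_i)=\exp(y_i(f+\jj_0))$, and all matrices are multiplied in order. Each order in $\hbar$ and $q$ involves finitely many diagrams.

Call a chord \emph{short} if its ends are consecutive and \emph{long} otherwise. We have $\varphi_\tau(0)=\log\tau$. So, by \eqref{eq:r}, the counterterm in \eqref{eq:M} amounts to adding to $\varphi'_\tau(y_i)$, on each short chord, a point mass $\varphi_\tau(0)$ at $y_i=0$. The right end $x_{i+1}$ of a short chord occurs in no field and in no other chord. Fix the remaining points, put $Y=x_{i+2}-x_i$, and let $a(y_i)$ be the product of all the matrices. The integral over $x_{i+1}$ is
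\begin{equation}\label{eq:parts}
\varphi_\tau(0)a(0)+\int_0^Y\varphi_\tau'(y)a(y)dy=\varphi_\tau(Y)a(Y)-\int_0^Y\varphi_\tau(y)a'(y)dy .
\end{equation}
Right ends of short chords are never consecutive, so we can apply \eqref{eq:parts} to all of them independently. In a boundary term the point $x_{i+1}$ disappears.

We obtain a finite sum of \emph{reduced diagrams}. In these the matrix factor is smooth and independent of $\tau$, the long chords still join non-consecutive points, and each short chord has become a factor $\varphi_\tau$ of the gap following its left end. Moreover
$$|\varphi'_\tau(y)|\leq\tfrac12|\cot\tfrac y2|,\qquad |\varphi_\tau(y_i)|\leq|\log\sin\tfrac{y_i}2|\leq C\big(y_i(2\pi-y_i)\big)^{-1/8}\leq C(y_{i-1}y_i)^{-1/8}.$$
So the integrand is dominated, uniformly in $\tau$, by a function as in Lemma \ref{lem:estimate}.

The kernel of a diagram is the integral over the points that are not legs. Its squared $L^2$ norm is an integral over the legs and two copies of the other points. Split this integral according to the order of all these points. Inserting points keeps long chords long and only shrinks the two gaps next to a given point. Hence each piece is again dominated as in Lemma \ref{lem:estimate}, and dominated convergence gives convergence of the kernels in $L^2$.
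\end{proof}

\subsection{Fusion and $RTT$ relations}

We use subscripts $1$ and $2$ for the factors of a tensor product of modules.

\begin{proposition}\label{prop:fusion}
We have $M(V,\jj)_1\star M(W,\jj')_2=M\big(V\otimes W,\ \jj\otimes1+1\otimes\jj'+\frac\hbar2r\big)$.
\end{proposition}

\begin{proof}
For $x_1<\dots<x_n$, the derivative $\delta^n\Hol/\delta q^{a_1}(x_1)\cdots\delta q^{a_n}(x_n)$ is the holonomy with $X_{a_i}$ inserted at $x_i$. So the $n$-th term of $\Hol(V,\jj)_1*\Hol(W,\jj')_2$ is the tensor product of the two holonomies with $\frac\hbar2r$ inserted at $n$ points, integrated over $x_1<\dots<x_n$. The sum over $n$ is the Dyson series of $\Hol(V\otimes W,\jj\otimes1+1\otimes\jj'+\frac\hbar2r)$. The counterterms of $V$ and $W$ add up to that of $V\otimes W$. By \eqref{eq:wick} the identity holds for $M_\tau$ and $\star_\tau$. Proposition \ref{prop:limit} allows us to let $\tau\to0$.
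\end{proof}

We use the following facts on the Yangian $Y(\g)$; see \cite{Dri85} and \cite[Chapter 12]{CP94}. All modules are finite dimensional.
\begin{itemize}
\item[(Y1)] $Y(\g)$ is generated by $\g$ and elements $J(X)$, linear in $X\in\g$, with $[X',J(X)]=J([X',X])$. On a tensor product $J(X)$ acts as $J(X)\otimes1+1\otimes J(X)+\frac12[X\otimes1,\Omega]$.
\item[(Y2)] Replacing $J(X)$ by $J(X)+aX$ turns a module $W$ into a module $W(a)$. For irreducible $V$, $W$ there is a rational, generically invertible function $R_{VW}(a)\in\End(V\otimes W)$ which, followed by the flip, is a morphism $V(a)\otimes W\to W\otimes V(a)$.
\item[(Y3)] An irreducible module has a $\g$-weight $\mu$ of multiplicity one such that all other weights are $\mu$ minus a sum of positive roots. Every fundamental weight occurs as such a $\mu$.
\end{itemize}
We define the \emph{quantum monodromy matrix} and the \emph{transfer matrix} of a $Y(\g)$-module $W$ by
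$$M_W(\lambda)=M\big(W,\lambda e_\theta+\hbar J(e_\theta)\big),\qquad T_W(\lambda)=\Tr M_W(\lambda).$$
Their kernels are entire in $\lambda$. At $\hbar=0$ they are the classical holonomy of $\mathscr L$ and its trace.

\begin{theorem}\label{thm:RTT}
For irreducible $V$, $W$ and $\lambda\neq\lambda'$ we have
$$R_{VW}\Big(\frac{\lambda-\lambda'}\hbar\Big)\,M_V(\lambda)_1\star M_W(\lambda')_2=M_W(\lambda')_2\star M_V(\lambda)_1\,R_{VW}\Big(\frac{\lambda-\lambda'}\hbar\Big).$$
The transfer matrices are additive in exact sequences, and for all $V$, $W$, $\lambda$, $\lambda'$
\begin{equation}\label{eq:T}
T_V(\lambda)\star T_W(\lambda)=T_{V\otimes W}(\lambda),\qquad T_{W(a)}(\lambda)=T_W(\lambda+a\hbar),\qquad[T_V(\lambda),T_W(\lambda')]=0 .
\end{equation}
\end{theorem}

\begin{proof}
By Proposition \ref{prop:fusion} the two products of monodromy matrices are $M(V\otimes W,\jj^\pm)$, where
$$\jj^\pm=(\lambda e_\theta+\hbar J(e_\theta))\otimes1+1\otimes(\lambda'e_\theta+\hbar J(e_\theta))\pm\tfrac\hbar2r .$$
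By (Y1) and (Y2) the $R$-matrix commutes with $\g$ and conjugates $\jj^+$ into $\jj^-$. This proves the first identity, over Laurent series in $\hbar$. Taking traces gives commutativity for irreducible modules and $\lambda\neq\lambda'$. Additivity holds because $M_W$ preserves submodules. Together with continuity in $\lambda'$ it gives commutativity in general. The other two relations follow from Proposition \ref{prop:fusion}, (Y1) and the definition of $W(a)$.
\end{proof}

\section{Transfer matrices on the Fock space}

The trace of $M_\tau$ is invariant under rotations of the circle, so $T_W(\lambda)$ is an element of $\cA_q$ of index zero. In this section we show that it comes from $\cA_u$, and that the resulting series converges on the Fock space.

\subsection{Quantum gauge transformations}

\begin{lemma}\label{lem:gauge}
For each $\n$-valued trigonometric polynomial $\nu$ there is a continuous derivation $D_\nu=\delta_\nu+O(\hbar)$ of $(\cA_q,\star)$ that annihilates all $T_W(\lambda)$ and all modes of the differential polynomials $u^\alpha(q)$.
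\end{lemma}

\begin{proof}
The vector field $\delta_\nu$ is affine and its linear part preserves $r$, so it is a derivation of $*$. By \eqref{eq:wick}, the operator $e^{\Delta_\tau}\delta_\nu e^{-\Delta_\tau}=\delta_\nu+[\Delta_\tau,\delta_\nu]$ is a derivation of $\star_\tau$. The trace of the holonomy is gauge invariant, because $\n$ commutes with $e_\theta$ and $J(e_\theta)$. Hence this operator annihilates $\Tr M_\tau$.

The commutator $[\Delta_\tau,\delta_\nu]$ has the same form as $\Delta_\tau$, with kernel
$$[\nu(x)\otimes1+1\otimes\nu(y),C_\tau(x,y)]=\frac\hbar{2\pi i}\varphi'_\tau(y-x)\,[(\nu(x)-\nu(y))\otimes1,r].$$
As $\tau\to0$ this converges boundedly to a trigonometric polynomial. In the limit we get an operator $D_\nu$, equal to $\delta_\nu$ plus $\hbar$ times a finite sum of second derivatives in the modes, and $D_\nu T_W(\lambda)=0$. It is a derivation of $\star$ on polynomials, hence on $\cA_q$ by continuity. By \eqref{eq:r} its second order part removes two fields of total weight greater than $h$. So this part annihilates $u^\alpha(q)$, and so does $\delta_\nu$.
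\end{proof}

\subsection{Quantum reduction}

Let $\hu^\alpha_k\in\cA_q$ be the $k$-th mode of $u^\alpha(q)$.

\begin{proposition}\label{prop:reduction}
The assignment $u^\alpha_k\mapsto\hu^\alpha_k$ extends to a continuous injective homomorphism $\iota:(\cA_u,\star)\to(\cA_q,\star)$. If $F\in\cA_q$ has index zero and is annihilated by all $D_\nu$, then $F$ lies in the image of $\iota$. If moreover $F$ is local of weight at most $w$, so is $\iota^{-1}F$.
\end{proposition}

\begin{proof}
A contraction in \eqref{eq:starq} removes fields of total weight at least $h+1$, while $d_\alpha+d_\beta\leq2h$. So $\hu^\alpha_k\star\hu^\beta_l$ involves at most one contraction. By \eqref{eq:darboux} we get $[\hu^\alpha_k,\hu^\beta_l]=i\hbar k\,\eta^{\alpha\beta}\delta_{k+l,0}$. Thus $\iota$ is a homomorphism on polynomials, given by
$$\iota(u^{\alpha_1}_{k_1}\cdots u^{\alpha_n}_{k_n})=\hu^{\alpha_1}_{k_1}\star\dots\star\hu^{\alpha_n}_{k_n},\qquad k_1\leq\dots\leq k_n .$$
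A term on the right of order $l$ in $\hbar$ has degree at least $n-2l$ in $q$. The sum of its positive mode numbers is at least the sum of the positive $k_i$, since a right factor is never differentiated in positive modes. Hence, for a given index, each term arises from finitely many monomials in $u$, and $\iota$ extends continuously. Modulo $\hbar$ it is the substitution $u=u(q)$, so it is injective.

Next we show that $\iota$ preserves locality and does not increase weights. By Wick's theorem, $\iota(u^{\alpha_1}(x_1)\cdots u^{\alpha_n}(x_n))$ is a finite sum of products of differential polynomials in $q$ at the points $x_i$ and of propagators. The propagators are rational functions of the $e^{i(x_i-x_j)}$ with poles on the diagonals. When $q$ is a trigonometric polynomial, the bound on mode numbers shows that the whole sum is a trigonometric polynomial in the $x_i$, so the poles cancel. Its derivatives on the diagonal $x_1=\dots=x_n$ are then computed by Taylor expansion and are differential polynomials in $q$. A contraction that removes weight $h+s$ produces $\hbar$ and a pole of order at most $s$, so the weight does not increase.

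Let now $F$ be annihilated by all $D_\nu$. Then $F|_{\hbar=0}$ is a gauge invariant formal series. So it equals $F_0(u(q))$, where $F_0$ is its restriction to $\mathfrak s$-valued functions, written in the variables $u$. By Lemma \ref{lem:gauge}, $(F-\iota F_0)/\hbar$ is again annihilated by all $D_\nu$, and we iterate. If $F$ is local of weight at most $w$, then so is $F_0$, and $(F-\iota F_0)/\hbar$ is local of weight at most $w-h$. In this case the iteration stops.
\end{proof}

\subsection{Convergence}

By Lemma \ref{lem:gauge} and Proposition \ref{prop:reduction}, $T_W(\lambda)$ is the image of a unique element of $\cA_u$ of index zero. Outside the next proof we denote this element by $T_W(\lambda)$ too.

\begin{theorem}\label{thm:entire}
The matrix entries of $T_W(\lambda)$ on each level $\mathsf F_n$ are entire functions of $(\lambda,\hbar,u^1_0,\dots,u^N_0)$. The relations \eqref{eq:T} hold on the Fock space for all complex values of these parameters.
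\end{theorem}

\begin{proof}
The second statement follows from the first. We write $\|\cdot\|$ for the sum of the absolute values of the coefficients of a polynomial. Constants may depend on $\g$, $W$ and $n$.

We first estimate $T=T_W(\lambda)\in\cA_q$. Expand it as in Section \ref{sec:ren}, but with $U=1$ and with three kinds of vertices, $f$, $\lambda e_\theta$ and $\hbar J(e_\theta)$. Let $T_{m,k}$ be the sum of the diagrams with $m$ points and $k$ chords. The trace of a diagram vanishes unless its matrices have total height zero, and this fixes the number of vertices $f$. If there are $l$ other vertices and the legs have total weight $w$, we get from \eqref{eq:r}
\begin{equation}\label{eq:count}
m=(h+1)k+hl+w .
\end{equation}
There are at most $C^mm^k$ diagrams in $T_{m,k}$, including the choice of indices. If $k_0$ of the chords are short, the reduced diagram has $m-k_0$ points, since $a'=0$ in \eqref{eq:parts}. By Lemma \ref{lem:estimate} its integral is at most $C^mm^{k-k_0+k_0/4}/(m-k_0)!\leq C^mm^{5k/4}/m!$. Hence, after restriction to the modes with numbers in $[-n,n]$,
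\begin{equation}\label{eq:bound}
\|T_{m,k}\|\leq C^mm^{9k/4}/m! .
\end{equation}

We now pass to the variables $u$. Let $\rho$ be the restriction to constant $\mathfrak s$-valued functions, on which the $u^\alpha_0$ are coordinates. For a polynomial $p$ in the $u_0^\alpha$ put $\sigma(p)=\rho\iota(p)$. When a star product of factors of index zero is evaluated at a constant function, only zero modes are contracted. So $\sigma(u_0^{\alpha_1}\cdots u_0^{\alpha_j})$ is a finite dimensional Moyal product of the polynomials $u^{\alpha_i}$ on $\bo$, restricted to $\mathfrak s$. Thus $\sigma=1+\sum_{k\geq1}\hbar^k\sigma_k$, where $\sigma_k$ lowers the weight by $(h+1)k$.

In a monomial of weight at most $m$ there are at most $(Cm^2)^k$ ways to place $k$ contractions. They replace at most $2k$ factors by members of a fixed finite list of polynomials and leave the other factors unchanged. So $\sigma_k$ has norm at most $(Cm^2)^k$ in weights up to $m$. Summing over compositions of $k$, the coefficient of $\hbar^k$ in $\sigma^{-1}$ has norm at most $(2Cm^2)^k$ there.

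Let $F\in\cA_u$ have index zero and let $p$ be its part containing only zero modes. Any other monomial of $F$ has a right factor of positive index, so it is annihilated by $\rho\iota$. Hence $p=\sigma^{-1}\rho\iota F$. Up to a constant and a power of $\hbar$, a matrix entry on $\mathsf F_n$ is therefore
$$\sigma^{-1}\rho\,(\iota B_+\star T\star\iota B_-),$$
where $B_\pm$ are fixed polynomials of index $\pm n$ in the positive, respectively negative, modes of $u$. The map $T\mapsto\rho(\iota B_+\star T\star\iota B_-)$ is a fixed polynomial differential operator in the modes with numbers in $[-n,n]$, followed by restriction. By \eqref{eq:count} it sends $T_{m,k}$ to a polynomial of weight at most $m-(h+1)k+C$ in $u_0$, which still satisfies \eqref{eq:bound}. On this polynomial only the terms of $\sigma^{-1}$ of order $k'$ with $(h+1)(k+k')\leq m+C$ are nonzero.

Since $h+1\geq3$, the diagrams with $m$ points contribute in all a polynomial in $(\lambda,\hbar,u_0)$ of degree at most $Cm$ and norm at most $C^mm^{3m/4}/m!$. The sum over $m$ converges uniformly on compact sets. Dividing by a power of $\hbar$ which divides the series preserves this.
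\end{proof}

\section{Transfer matrices and the quantum double ramification hierarchy}

In this section we show that the logarithm of a transfer matrix generates local Hamiltonians. We then identify them, in type $ADE$, with those of the quantum DR hierarchy.

\subsection{Local Hamiltonians}

Let $\g$ be any simple Lie algebra. Let $z$ tend to infinity along a ray on which $\mathrm{Re}\,z\beta(\Lambda)\neq0$ for all roots $\beta$ of $(\g,\mathfrak h')$. We call a root positive if this number is positive. Let $W$ be irreducible, with highest weight $\mu\in(\mathfrak h')^*$ as in (Y3), and put
$$S_W(z)=e^{-2\pi z\mu(\Lambda)}\,T_W(z^h).$$
Its value at $q=\hbar=0$ is $1$ up to an exponentially small term. So its logarithm for the star product is defined for large $z$.

\begin{theorem}\label{thm:local}
There are local functionals $Y^W_{s,l}\in\cA_u$ of weight at most $s+1$, finitely many for each $s$, such that
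\begin{equation}\label{eq:asympt}
\log S_W(z)\sim\sum_{s,l\geq0}z^{-s}(\log z)^l\,\iota Y^W_{s,l}.
\end{equation}
The expansion holds for the coefficient of each monomial in $\hbar$ and the modes that contains at least one mode. The $Y^W_{s,l}$, for all $W$, commute with each other and with all $T_V(\lambda)$. Moreover $Y^W_{s,0}|_{\hbar=0}=\int\mu(H_s)dx$ for $s\geq1$.
\end{theorem}

\begin{proof}
\emph{Step 1: replicas.} By \eqref{eq:T}, $S_W^{\star n}=e^{-2\pi nz\mu(\Lambda)}T_{W^{\otimes n}}(z^h)$ for all $n\geq1$. By cyclicity of the trace, $\delta T/\delta q^a(x)$ is the trace of $X_a$ times the monodromy from $x$ to $x+2\pi$. Euler's formula then expresses each part of positive degree in $q$ through the diagrams of Section \ref{sec:ren}, with an extra leg at the base point $x_0=x$, which is integrated over the circle.

Apply the inner automorphism used before \eqref{eq:abel}. A leg acquires the factor $z^{-p_a}$, and a chord or a vertex acquires $z^{1-h}$. The matrix factor of a diagram for $S_W^{\star n}$ becomes
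\begin{equation}\label{eq:beta}
\sum_{\beta_0,\dots,\beta_m}\Tr_{W^{\otimes n}}(Z_0\pi_{\beta_0}Z_1\pi_{\beta_1}\cdots Z_m\pi_{\beta_m})\ \exp\Big(-z\sum_i\beta_i(\Lambda)y_i\Big).
\end{equation}
Here each $Z_i$ is some $X_a$ or $J(e_\theta)$, and $\pi_\beta$ is the projector onto the $\mathfrak h'$-weight $n\mu-\beta$. We have $\mathrm{Re}\,z\beta(\Lambda)>0$ unless $\beta=0$. We apply \eqref{eq:parts} to each exponential separately. By Lemma \ref{lem:estimate}, every resulting integral grows at most polynomially in $z$. If no $\beta_i$ is zero, it is exponentially small, since $\sum y_i=2\pi$.

Suppose that exactly $p\geq1$ of the $\beta_i$ are zero. Each $Z_i$ shifts weights by roots or by zero, so the $\beta_i$ lie in a finite set independent of $n$. Since $\pi_0$ has rank one, the trace in \eqref{eq:beta} is a product of $p$ factors. Each is the diagonal entry of a nonempty word $Z\pi_\beta Z\cdots Z$ at the highest weight vector. On $W^{\otimes n}$ we have $X_a=\sum_iX_a^{(i)}$ and $J(e_\theta)=\sum_iJ(e_\theta)^{(i)}+\frac12\sum_{i<j}r^{(ij)}$. Expand the word and group its terms by the set of tensor factors on which they act. The contribution of a set depends only on its size, so the entry has the form $\sum_{j\geq1}c_j\binom nj$. Hence the trace is a polynomial in $n$ divisible by $n^p$.

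On the other hand, modulo exponentially small functions, each coefficient of $S_W^{\star n}=\exp(n\log S_W)$ is a polynomial in $n$ whose linear term is given by $\log S_W$. We compare the two polynomials at finitely many values of $n$. It follows that, modulo exponentially small functions, $\log S_W$ is a constant linear combination of the integrals with $p=1$.

\emph{Step 2: locality.} Consider a reduced diagram with $p=1$, and call the gap with $\beta_i=0$ distinguished. If a boundary term in \eqref{eq:parts} has set this gap to zero, the integral is exponentially small. Otherwise we integrate over $x$ and the vector $y$ of the other gaps, and the exponential is bounded by $e^{-c|z||y|}$ with $c>0$. So only small $y$ matters, and all the points are close to $x$ on the circle.

In this region each factor $\frac12\cot$ is $\pm1/\ell(y)$ times an analytic function, and each factor $\log\sin$ is $\log\ell(y)$ plus an analytic function, where $\ell$ is a sum of components of $y$. Expand the analytic functions and the fields in Taylor series at $y=0$. By Lemma \ref{lem:estimate}, a remainder of order $L$ contributes $O(|z|^{C-L})$. In the other terms we extend the integral to all $y>0$ and rescale $y$ by $|z|$. This gives an expansion in $z^{-s}(\log z)^l$ whose coefficients are local functionals of $q$.

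We count the powers of $z$. Each point other than $x$ gives $z^{-1}$. Each long chord gives $z$. So does each short chord, through either $a'$ or the loss of one integration in \eqref{eq:parts}. Each order in the Taylor expansion gives $z^{-1}$ and at most one derivative. Including the factors from Step 1, we have an overall $z$, then $z^{-p_a-1}$ for each leg and $z^{-h}$ for each chord or vertex, that is, for each power of $\hbar$. So finitely many diagrams contribute to $z^{-s}$, and the coefficient has weight at most $s+1$.

\emph{Step 3: conclusion.} The element $\log S_W(z)$ commutes with all $T_V(\lambda)$ and is annihilated by all $D_\nu$. These operations are continuous and asymptotic expansions are unique, so the coefficients have the same properties. By Proposition \ref{prop:reduction} they have the form $\iota Y^W_{s,l}$ with $Y^W_{s,l}$ local of weight at most $s+1$. They commute with every $\log S_V$, hence with its coefficients. At $\hbar=0$, $T_W$ is the trace of the classical holonomy. The usual WKB argument, applied to truncations of the formal conjugation to \eqref{eq:abel}, gives $\log S_W\sim\sum z^{-s}\int\mu(H_s)dx$ in each degree.
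\end{proof}

Let $\cY$ be the $\C[\hbar]$-span of $1$ and all the $Y^W_{s,l}$. By (Y3), each homogeneous element of $\cH$ is the classical limit of an element of $\cY$ of at most the same weight.

\subsection{The centralizer of one Hamiltonian}

From now until Section \ref{sec:examples}, $\g$ is of type $ADE$. The Frobenius algebra at a point $u\in\C^N$ is the algebra of functions on the critical scheme of a miniversal deformation $\Phi_u(\xi,\zeta)$, and $e_\alpha$ corresponds to $\p\Phi/\p u^\alpha$ \cite{Her02}. We take
$$A_N:\ \zeta^2+Q(\xi),\qquad D_N:\ \xi\zeta^2+s\zeta+Q(\xi),\qquad E_N:\ \zeta^3+P(\xi)\zeta+Q(\xi).$$
Writing $[j]$ for an arbitrary polynomial of degree at most $j$, we have $Q=\xi^{N+1}+[N-1]$ for $A_N$ and $Q=\xi^{N-1}+[N-2]$ for $D_N$. The pair $(P,Q)$ is $([2],\xi^4+[2])$, $(\xi^3+[1],[4])$ and $([3],\xi^5+[3])$ for $E_6$, $E_7$ and $E_8$.

The flat coordinate $v=u^N$ is a nonzero multiple of the only coefficient of weight $2$. Let $N\geq2$. By homogeneity, $\p\Phi/\p u^2$ is a nonzero multiple of $\xi$ plus a function of $u$; in type $D_4$ we choose $e_2$ so that this holds. Let $b_1,\dots,b_N$ be its values at the critical points, which are the eigenvalues of multiplication by $e_2$. Let $w^1,\dots,w^N$ be the canonical coordinates.

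\begin{lemma}\label{lem:crit}
Let $N\geq2$. For generic $u$ the $b_i$ are distinct and $\p b_i/\p w^i\neq0$ for each $i$. In types $D$ and $E$ there is a point $u_*$ with $v\neq0$ at which $\Phi$ has two nondegenerate critical points with the same coordinate $\xi$.
\end{lemma}

\begin{proof}
A critical point is determined by $\xi$ in type $A$, and in type $D$ if $s\neq0$. In type $E$, two critical points with the same $\xi$ have opposite nonzero $\zeta$, which forces $P'(\xi)=Q'(\xi)=0$. So the $b_i$ are generically distinct.

In type $D$ we get $u_*$ by taking $s=0$ and $Q$ generic, with critical points $(0,\pm\sqrt{-Q'(0)})$. In type $E$ we take $P(0)=-3$, $P'(0)=Q'(0)=0$ and the other coefficients generic. The critical points $(0,\pm1)$ then have Hessians $6(P''(0)\pm Q''(0))\neq0$.

Some $\Phi_u$ has a degenerate critical point with $\p_\zeta^2\Phi\neq0$. In type $A$ take $u=0$. In type $D$ take $s=0$ and $Q=(\xi-1)^{N-1}$. In type $E$ add the condition $Q''(0)=-P''(0)$ to those above. By openness of versality we may assume that this critical point has type $A_2$. Its local algebra is generated by $\xi$.

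Near such a $u$ the manifold with its multiplication splits off an $A_2$ factor \cite{Her02}. This factor has coordinates $s_0,s_1$ in which its idempotents are $\frac12(\p_{s_0}\pm s_1^{-1/2}\p_{s_1})$. The component of $e_2$ along it is $a\,\p_{s_0}+c\,\p_{s_1}$, where $a$ and $c$ are holomorphic, and $c\neq0$ at our point because $\xi$ generates the local algebra. The derivative of the eigenvalue $a+cs_1^{1/2}$ along its idempotent is $c/(4s_1)+O(s_1^{-1/2})$, which is not zero. This proves $\p b_i/\p w^i\neq0$ for one $i$. The total critical locus of the family is irreducible, so analytic continuation gives it for all $i$.
\end{proof}

For a classical local functional $F$, the Hamiltonian vector field $\eta\,\p_x\,\delta F/\delta u$ vanishes at each constant function $u$. Its linearization there acts on multiples of $e^{ikx}$ by a matrix $ik\,F''(u,k)$, where $F''$ is polynomial in $u$ and $k$. Poisson brackets go to commutators of these linearizations, up to a fixed constant factor. The matrix $F''(u,0)$ is the Hessian of the part of $F$ without derivatives, with one index raised. In particular $\og_{\beta,0}''(u,0)$ is multiplication by $e_\beta$.

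We put $\oG=\oG_{2,0}$ if $N\geq2$ and $\oG=\oG_{1,1}$ if $N=1$, and $\og=\oG|_{\hbar=0}$. The dispersionless flow of $\og$ is $\p_tw^i=b_i\p_xw^i$ (no summation). For $N=1$ we set $b_1=w^1=u^1$, so that $\p b_1/\p w^1\neq0$ here too. Statements of the following kind are familiar in the Dubrovin-Zhang theory \cite{DLZ18}. We include a proof.

\begin{lemma}\label{lem:centralizer}
A classical local functional $F$ with $\{F,\og\}=0$ lies in $\cH\oplus\C$.
\end{lemma}

\begin{proof}
Let $F_0(u)$ be the part of the density without derivatives. The matrix $F''(u,0)$ commutes with $\og''(u,0)$, a multiplication operator with generically simple spectrum. So it is a multiplication operator, which means that $\p_\alpha\p_\beta F_0=c^\gamma_{\alpha\beta}\p_\gamma\p_1F_0$, where $c^\gamma_{\alpha\beta}$ are the structure constants. These do not depend on $u^1$, so $\p_1F_0$ solves the same system. A solution independent of $u^1$ is affine. The derivative-free parts $\theta_{\alpha,d}$ of the $\og_{\alpha,d}$ are solutions, with $\p_1\theta_{\alpha,d+1}=\theta_{\alpha,d}$ and $\theta_{\alpha,-1}=\eta_{\alpha\beta}u^\beta$. By induction on the degree in $u^1$, $F_0$ is a combination of $1$ and the $\theta_{\alpha,d}$. We may therefore assume $F_0=0$, and we must show that $F=0$.

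Otherwise, the part of $F$ with the fewest derivatives generates a symmetry $\p_sw^i=K^i$ of the dispersionless flow. It has order $m\geq2$, because $\delta F/\delta u$ contains derivatives. Write $w^j_l=\p_x^lw^j$. With no summation over $i$, we have
$$\p_tK^i=b_i\p_xK^i+w^i_1\sum_j\frac{\p b_i}{\p w^j}K^j .$$
The coefficient of $w^j_{m+1}$ shows that $\p K^i/\p w^j_m=0$ for $j\neq i$. So $a=\p K^i/\p w^i_m$ is nonzero for some $i$. Put $\nabla=\p_t-b_i\p_x$. Differentiating the equation in $w^i_m$ gives $\nabla a=-ma\,\p_xb_i$. Since $\nabla w^i_1=w^i_1\p_xb_i$, the function $I=a\,(w_1^i)^m$ satisfies $\nabla I=0$. It is polynomial in the derivatives.

The operator $\nabla$ equals $\sum_{j}\sum_{l\geq1}(b_j-b_i)w^j_{l+1}\p/\p w^j_l$ plus terms that raise the polynomial degree in the derivatives. So the part of $I$ of lowest polynomial degree is annihilated by this sum. Looking at the highest derivative of $w^j$, we see that this part contains no derivative of $w^j$ for $j\neq i$. Hence $I$ stays nonzero when these $w^j$ are set to generic constants.

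The flow then reduces to $\p_tw=b(w)\p_xw$ with $b'\neq0$, and $I$ is constant along its characteristics. The solutions are given by $x=x_0(w)-tb(w)$. For fixed $w$ all the derivatives $w_l$, $l\geq1$, are rational in $t$ and tend to zero as $t\to\infty$. So $I=0$, a contradiction.
\end{proof}

\subsection{The $ADE$ quantum double ramification hierarchies}

Let $\cG$ be the $\C[\hbar]$-span of $1$ and the quantum DR Hamiltonians $\oG_{\alpha,d}$, $d\geq-1$.

\begin{theorem}\label{thm:main}
For every simple singularity we have $\cY=\cG$. That is, the coefficients of the expansions \eqref{eq:asympt} of the Yangian transfer matrices span, up to constants, exactly the quantum double ramification hierarchy. In particular
$$[\,T_W(\lambda),\oG_{\alpha,d}\,]=0$$
on the Fock space, for every finite dimensional $Y(\g)$-module $W$, all $\alpha$ and $d$, and all complex values of $\lambda$, $\hbar$ and the zero modes.
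\end{theorem}

\begin{proof}
It is enough to prove that $\cY$ commutes with $\oG$. Indeed, let $F$ be a local functional of weight at most $w$ commuting with $\oG$. By Lemma \ref{lem:centralizer} its classical limit lies in $\cH\oplus\C$. Subtract from $F$ an element of $\cY$ of weight at most $w$ with the same classical limit, and divide by $\hbar$. The result commutes with $\oG$ and has weight at most $w-h$. By induction $F\in\cY$. The same argument applies to $\cG$, so both spaces equal the local centralizer of $\oG$. The last statement then follows from Theorems \ref{thm:local} and \ref{thm:entire}.

Choose $Y\in\cY$ with classical limit $\og$ and at most the same weight. We show that $Y-\oG$ commutes with all local functionals. If $N=1$, then $(Y-\oG)/\hbar$ has weight at most $4$. It is a combination of $1$, $\int u\,dx$ and $\int u^2dx$, and we are done.

Let $N\geq2$. Then $\og$ has weight $2h+2-d_2=h+d_{N-1}$, so $(Y-\oG)/\hbar$ has weight at most $d_{N-1}$. This number is $3,4,5,6,8$ in types $A,D,E_6,E_7,E_8$, and it is at most $h$. Hence, modulo constants and the central elements $u^\alpha_0$, we have $Y=\oG+\hbar K$, where $K$ is a combination with complex coefficients of the integrals of
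\begin{equation}\label{eq:list}
v^2,\quad v^3,\quad v^4,\quad v_x^2,\quad v\,v_x^2,\quad v_{xx}^2 .
\end{equation}
In type $A$ their weights are too large, so $K=0$. We prove that $K=0$ in types $D$ and $E$ as well.

Since $dv$ is a nonzero multiple of $\eta(e_1,\cdot)$, we have $K''(u,k)=\chi(v,k)\,e_1\otimes\eta(e_1,\cdot)$ for a polynomial $\chi$. The densities \eqref{eq:list} contribute to $\chi$ nonzero multiples of $1,v,v^2,k^2,vk^2,k^4$. So it suffices to show that $\chi=0$.

Let $u_*$ be as in Lemma \ref{lem:crit} and let $\epsilon_\pm$ be the idempotents of its two critical points. Choose a combination $\widetilde g$ of the $\og_{\beta,0}$ such that $\epsilon_\pm$ are eigenvectors of $\widetilde g''(u_*,0)$ with simple eigenvalues. Near $(u_*,0)$ these extend to holomorphic eigenvalues $a_+\neq a_-$ of $\widetilde g''(u,k)$, with spectral projectors $\Pi_\pm$ of rank one. The matrix $\og''(u,k)$ commutes with $\widetilde g''(u,k)$, so it acts on the images of $\Pi_\pm$ by holomorphic functions $b_\pm(u,k)$. These agree at $(u_*,0)$.

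Lift $\widetilde g$ to $\widetilde G\in\cG$ and to $\widetilde Y\in\cY$, and write $\widetilde Y=\widetilde G+\hbar\widetilde K+O(\hbar^2)$. The coefficient of $\hbar^2$ in $[Y,\widetilde Y]-[\oG,\widetilde G]=0$ gives $\{K,\widetilde g\}+\{\og,\widetilde K\}=0$. Hence $[K'',\widetilde g'']+[\og'',\widetilde K'']=0$, and so
$$(a_--a_+)\,\Pi_+K''\Pi_-+(b_+-b_-)\,\Pi_+\widetilde K''\Pi_-=0 .$$
At $(u_*,0)$ we have $\Pi_+e_1=\epsilon_+\neq0$ and $\eta(e_1,\epsilon_-)=\eta(\epsilon_-,\epsilon_-)\neq0$. Therefore $\chi(v,k)$ vanishes on the germ $Z=\{b_+=b_-\}$.

By Lemma \ref{lem:crit}, $b_+-b_-$ is not identically zero on $\{k=0\}$. So $Z$ is a hypersurface germ and $\{k=0\}$ is not one of its components. Suppose that $\chi\neq0$. Then each component of $Z$ is a component of $\{\chi=0\}$, hence the preimage of an irreducible curve germ in the $(v,k)$-plane. By homogeneity $Z$ contains the curve $t\mapsto((t^{d_\alpha}u_*^\alpha),0)$ near $t=1$. Along it $v$ is not constant, since $v\neq0$ at $u_*$. A component of $Z$ containing this curve must then be $\{k=0\}$, a contradiction.
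\end{proof}

Let $T^{(i)}_m(\lambda)$ be the transfer matrix of the Kirillov-Reshetikhin module of highest weight $m\omega_i$, with its string of spectral parameters centred at a fixed point, and put $T^{(i)}_0=1$. These modules satisfy the $T$-system in the Grothendieck ring. This is proved in \cite{Nak03} for quantum affine algebras and passes to Yangians by \cite{GTL16}. Together with Theorems \ref{thm:entire} and \ref{thm:main} this gives the following.

\begin{corollary}
For any complex values of $\hbar$ and the zero modes, each joint eigenspace in $\mathsf F_n$ of an $ADE$ quantum double ramification hierarchy contains a joint eigenvector of all transfer matrices. Its eigenvalues are entire in $\lambda$ and satisfy
$$T^{(i)}_m(\lambda+\tfrac\hbar2)\,T^{(i)}_m(\lambda-\tfrac\hbar2)=T^{(i)}_{m+1}(\lambda)\,T^{(i)}_{m-1}(\lambda)+\prod_{j\sim i}T^{(j)}_m(\lambda),\qquad m\geq1,$$
where $j$ runs over the neighbours of $i$ in the Dynkin diagram.
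\end{corollary}

\subsection{The $A_1$, $D_4$, $B_3$ and $G_2$ hierarchies}\label{sec:examples}

The two dimensional representation of $\mathfrak{sl}_2$ and the three eight dimensional representations of $\mathfrak{so}_8$ extend to the Yangian with $J=0$ \cite{Dri85}. For them \eqref{eq:M} is the renormalized Weyl quantization of the classical holonomy, with no further correction. So the Weyl quantized Hill discriminant commutes with the quantum KdV hierarchy of \cite{BR16} and generates it. In type $D_4$, the quantized traces in the vector and the two spinor representations commute with the quantum hierarchy computed in \cite{CR19}. The fourth fundamental module is $\g\oplus\C$, and there the term $\hbar J(e_\theta)$ is needed.

The $B_3$ and $G_2$ hierarchies are obtained in \cite{CR19} from partial CohFTs, to which the quantum DR construction does not apply. Theorems \ref{thm:RTT}, \ref{thm:entire} and \ref{thm:local} hold for them, as for every simple Lie algebra.

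\end{document}
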